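\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathbb I}
\newcommand{\TL}{\mathbb T_L^d}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fD}{\mathfrak D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{\bf\Large Convergence of the Action for Gradient Particle Systems\\ without Growth or Convexity Assumptions}
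\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the microscopic action, a relative entropy on path space, for lattice particle systems of gradient type with factorised jump rates. We assume only that the one-site partition function and the mean jump rate are finite at every fugacity. In every dimension, we prove that the rescaled action $\Gamma$-converges to the action of Macroscopic Fluctuation Theory, and that the free energy obeys the chain rule along every path of finite action. The hydrodynamic limit and a full large deviation principle follow, also under a non-conservative driving field. This covers zero-range processes with sublinear, superlinear and non-monotone rates. For zero-range processes in dimension at least two, we show that the assumption cannot be dropped.
\end{abstract}

\section{Introduction}

The relative entropy of an observed process with respect to a reversible Markov chain is governed by a free energy difference and two dissipation terms, built from non-quadratic Legendre duals $\Psi$ and $\Psi^\star$ \cite{MN,MPR}. The action of Macroscopic Fluctuation Theory (MFT) \cite{MFT} has the same form, with quadratic dissipation. Kaiser, Jack and Zimmer \cite{KJZ} conjectured that the first structure converges to the second in the hydrodynamic limit, and gave a partial answer for gradient systems with factorised rates; see also \cite{FS}. They proved a lower bound on the action, assuming that the observed process concentrates on a single path. They also proved convergence for observed processes obtained by adding a smooth potential, assuming the hydrodynamic limit of these processes. Both results require the nonlinearity $\phi$ of the hydrodynamic equation to be bi-Lipschitz. Their proof of the chain rule, which is what makes the two results match, also needs a bi-Lipschitz mobility and McCann's convexity condition.

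We prove the conjecture for their class of rates with none of these assumptions. Sequences of bounded action are compact and satisfy the lower bound. Every path of finite action has a recovery sequence, and for well-prepared data the three terms converge separately along it. For the zero-range process with jump rate $g$, our only hypothesis is
\begin{equation}\label{eq:zrp}
\bigl(g(1)g(2)\cdots g(n)\bigr)^{1/n}\longrightarrow\infty .
\end{equation}
In dimension $d\ge2$ we show that the result is false when the lower limit in \eqref{eq:zrp} is positive and finite.

Such a convergence is essentially equivalent to a large deviation principle \cite{Mar}, and the strongest earlier results are stated in that language. For simple exclusion the principle goes back to \cite{KOV}; see also \cite{QRV}. For zero-range processes, the upper and lower bounds of \cite{BKL} were not known to match until the work of Fehrman and Gess \cite{FG}, who assumed among other things that $\sqrt\phi$ is convex or concave. Fehrman, Gess and Heydecker \cite{FGH} removed that assumption, and worked on all of $\mathbb Z^d$, for non-decreasing Lipschitz rates with $g(n+k)\ge g(n)+\delta$ for some $k,\delta>0$. Such rates grow linearly. Gess and Heydecker \cite{GH1,GH2} treated $g(n)=n^\gamma$ with $\gamma>1$ in a different limit, where the particle size tends to zero, and deduced the chain rule for the porous medium equation. Heinze, Mielke and Stephan \cite{HMS} used this to prove convergence of a deterministic $\Psi$-$\Psi^\star$ discretisation. We are not aware of an earlier proof of even the law of large numbers under \eqref{eq:zrp} alone.

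Our argument has three new ingredients. The first concerns the chain rule. We regularise the free energy by an obstacle problem, and a Caccioppoli inequality for its solution replaces the commutator estimates of \cite{FG,FGH}. No information on the shape of $\phi$ is then needed. The second concerns uniform integrability of the jump rates, the main difficulty in \cite{GH2}. We apply the Sobolev inequality to the position of one particle, with all the others frozen, which gives the estimate in one step for any $g$. The third is a recovery sequence driven by a feedback field, normalised by the empirical mobility. Its cost is bounded deterministically, so the target path need not be approximated by smooth ones.

We work on the torus, and we do not treat non-gradient systems. When \eqref{eq:zrp} fails, we do not identify the correct limit, and we do not decide whether MFT extends to measure-valued paths in $d=1$.

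Section~\ref{sec:setting} introduces the systems and Section~\ref{sec:results} states the results. Section~\ref{sec:pde} is purely analytic and proves the chain rule and a uniqueness theorem. Section~\ref{sec:proofs} proves the limit theorems.

\section{Interacting Particle Systems}\label{sec:setting}

\subsection{Jump Rates and Invariant Measures}

Let $N\in\mathbb N\cup\{\infty\}$ and $\mathbb S=\{n\in\mathbb N_0:n\le N\}$. Configurations are elements $\eta$ of $\Omega_L=\mathbb S^{\TL}$, where $\TL=\mathbb Z^d/L\mathbb Z^d$ and $L\ge3$. Moving one particle from $i$ to $j$ turns $\eta$ into $\eta^{ij}$. For any two sites $i\ne j$ put
\[
c_{ij}(\eta)=g(\eta(i))\,g_2(\eta(j)).
\]
Here $g,g_2\ge0$, the function $g$ vanishes exactly at $0$, the function $g_2$ vanishes exactly at $N$, and $g_2(0)=1$. As in \cite{KJZ}, the system is of \emph{gradient type} if $c_{ij}-c_{ji}=\mathrm d(\eta(i))-\mathrm d(\eta(j))$ for some function $\mathrm d$. Taking $\eta(j)=0$ and then $\eta(j)=1$ shows that this means $g_2=1-\kappa g$ for a constant $\kappa$, and then
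\begin{equation}\label{eq:grad}
c_{ij}(\eta)-c_{ji}(\eta)=g(\eta(i))-g(\eta(j)).
\end{equation}
Let $\omega(n)=\prod_{k=1}^n g_2(k-1)/g(k)$ and $Z(z)=\sum_{n\in\mathbb S}\omega(n)z^n$. Apart from the gradient property, our only assumption on the model is
\begin{equation}\tag{A}\label{eq:A}
\sum_{n\in\mathbb S}\omega(n)\bigl(1+g(n)\bigr)z^n<\infty\qquad\text{for all }z>0 .
\end{equation}
It is also made in \cite{KJZ}. It excludes $\kappa<0$, for which $\omega(n)g(n)\ge|\kappa|^{n-1}$. For $\kappa\ge0$ it just says that $Z$ is finite everywhere. After a change of the time unit there are two cases: $\kappa=0$, the zero-range process, and $\kappa=1$, where $g\le1$. Note that $c_{ij}\le g(\eta(i))$ in both.

For $a\in[0,N)$, let $z(a)$ be the fugacity at which $\nu_a(n)=\omega(n)z^n/Z(z)$ has mean $a$. If $N<\infty$, let $\nu_N=\delta_N$. Define $\phi(a)=\nu_a(g)$, $\chi(a)=\nu_a(g)\nu_a(g_2)$ and
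\[
f(a)=\sup_{\theta\in\R}\bigl[a\theta-\log\bigl(Z(e^\theta)/Z(1)\bigr)\bigr]\ge0 .
\]
The identity $\nu_a(n+1)g(n+1)=z(a)\nu_a(n)g_2(n)$ gives
\[
\phi=\frac{z}{1+\kappa z},\qquad \chi=\phi(1-\kappa\phi),\qquad f'=\log z,\qquad \phi'=\chi f''.
\]
On $[0,N)$ the function $\phi$ is smooth with $\phi'>0$, and $f'$ maps $(0,N)$ onto $\R$. We also use
\[
\vartheta=2\sqrt\phi\quad(\kappa=0),\qquad \vartheta=2\arcsin\sqrt\phi\quad(\kappa=1),\qquad\text{so that}\quad \vartheta'=\phi'/\sqrt\chi=\sqrt\chi f''.
\]

Let $\Lambda=\R^d/\mathbb Z^d$ and $V\in C^2(\Lambda)$. Let $\nu^V$ be the product measure on $\Omega_L$ with fugacity $e^{-V(i/L)}$ at site $i$. (The density parameter of \cite{KJZ} is absorbed by adding a constant to $V$.) Writing $\cH$ for relative entropy, the microscopic free energy is $\F_L^V(\mu)=\cH(\mu|\nu^V)$. The macroscopic free energy of a finite measure $\pi\in\mathcal M_+(\Lambda)$ is
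\begin{equation}\label{eq:F}
\F^V(\pi)=\sup_{\varphi\in C(\Lambda)}\Bigl[\langle\pi,\varphi\rangle-\int_\Lambda\log\frac{Z(e^{\varphi-V})}{Z(e^{-V})}\Bigr].
\end{equation}
We recall two classical consequences of \eqref{eq:A}; see \cite{KL,KJZ}. First, $\F^V(\pi)$ is infinite unless $\pi$ has a density $\rho\le N$, and then it equals $\int(f(\rho)+V\rho)$ up to an additive constant. Second, under $\nu^V$ the empirical measure $\Theta_L(\eta)=L^{-d}\sum_i\eta(i)\delta_{i/L}$ satisfies a large deviation principle with speed $L^d$ and rate function $\F^V$. We identify measures with their densities.

\subsection{Path Measures and the Microscopic Action}

Fix $T>0$, put $\Lambda_T=[0,T]\times\Lambda$, and let $E\in C(\Lambda_T;\R^d)$. In the \emph{reference process}, a particle jumps from $i$ to a neighbour $j=i+e$ at rate
\[
r_t^E(i,j)=L^2c_{ij}(\eta)\exp\Bigl(\frac1{2L}\int_0^1E_t\bigl(\tfrac{i+se}L\bigr)\cdot e\,ds\Bigr).
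\]
Its law with initial distribution $\mu$ is $P^E_{L,\mu}$. The choice $E=-\nabla V$ gives the processes of \cite{KJZ}, which are reversible for $\nu^V$. For general $E$ there is no detailed balance.

An \emph{observed process} is any probability measure $P_L$ on the Skorokhod space $\mathcal D([0,T];\Omega_L)$; it need not be Markov. We write $\mu_t^L$ for its marginals, $\bE$ for its expectation, and $Q_L$ for the law of $\pi^L=(\Theta_L(\eta_t))_t$ on $\mathcal D([0,T];\mathcal M_+(\Lambda))$, where $\mathcal M_+(\Lambda)$ has the weak topology. Its \emph{action} is
\[
\A_L^E(P_L)=\cH\bigl(P_L\,\big|\,P^E_{L,\mu_0^L}\bigr).
\]
We call the initial laws \emph{admissible} if, for some constant $C_{\rm tot}$,
\begin{equation}\label{eq:adm}
\mu_0^L\Bigl(\sum_i\eta(i)\le C_{\rm tot}L^d\Bigr)=1\quad\text{for all }L,\qquad \sup_LL^{-d}\F_L^0(\mu_0^L)<\infty .
\end{equation}
The state space is then finite for each $L$. If $P_L$ is absolutely continuous with respect to the reference process, its jumps have predictable intensities $\lambda_t(i,j)$, and Girsanov's theorem \cite{Jac,Leo} gives
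\begin{equation}\label{eq:gir}
\A_L^E(P_L)=\bE\int_0^T\sum_{|i-j|=1}\sH\bigl(\lambda_t(i,j)\,\big|\,r_t^E(i,j)\bigr)dt,\qquad \sH(q|p)=q\log\frac qp-q+p .
\end{equation}
We often use Fenchel's inequality
\begin{equation}\label{eq:fen}
qx\le \sH(q|p)+p(e^x-1),\qquad x\in\R .
\end{equation}

For $E=-\nabla V$ the dissipation terms are defined as follows. Consider an unordered pair $\{\eta,\eta'\}$ with $\eta'=\eta^{ij}$ and $|i-j|=1$. Let $q=\bE[\lambda_t(i,j);\eta_t=\eta]$ be the observed flux from $\eta$ to $\eta'$, and let $p$ be $\mu_t^L(\eta)$ times the reference rate of that jump. Let $q',p'$ be the same quantities for the reverse jump, and let $\jmath=q-q'$. Summing over such pairs, put
\[
\Psi_L(t)=2\sum\sup_{x\in\R}\bigl[\jmath x-2\sqrt{pp'}(\cosh x-1)\bigr],\qquad \Psi_L^\star(t)=2\sum\bigl(\sqrt p-\sqrt{p'}\bigr)^2 .
\]
These are the quantities $\Psi_L(\mu^L_t,\jmath^L_t)$ and $\Psi^\star_L(\mu^L_t,F^V(\mu^L_t))$ of \cite{KJZ}.

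\subsection{Macroscopic Functionals}

Let $\cX$ be the set of weakly continuous paths that have a density $\rho_t\le N$ at every time and satisfy $\phi(\rho)\in L^1(\Lambda_T)$. For $\rho\in\cX$ and $G\in C^\infty(\Lambda_T)$, put $\|\nabla G\|_\chi^2=\iint\chi(\rho)|\nabla G|^2$ and
\[
\sT_G(\rho)=\langle\rho_T,G_T\rangle-\langle\rho_0,G_0\rangle-\int_0^T\langle\rho_t,\partial_tG_t\rangle dt,\qquad
\sS_G^E(\rho)=\iint\bigl(\phi(\rho)\Delta G+\chi(\rho)E\cdot\nabla G\bigr),
\]
where $\iint$ is the integral over $\Lambda_T$. Following \cite{KJZ}, define
\[
\cE(\rho)=\sup_G\bigl[\sT_G-\tfrac12\|\nabla G\|_\chi^2\bigr],\qquad
\cE_V^\star(\rho)=\sup_G\bigl[\sS_G^{-\nabla V}-\tfrac12\|\nabla G\|_\chi^2\bigr].
\]
For paths with $\F^V(\pi_0)<\infty$, the \emph{macroscopic action} is
\begin{equation}\label{eq:Amac}
\A^V(\rho)=\tfrac12\bigl[\F^V(\rho_T)-\F^V(\rho_0)+\cE(\rho)+\cE_V^\star(\rho)\bigr]
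\end{equation}
on $\cX$, and $+\infty$ elsewhere. Let $\cR$ be the set of $\rho\in\cX$ with $\F^0(\rho_0)<\infty$ and $\cE_0^\star(\rho)<\infty$. Neither condition changes if $0$ is replaced by $V$. The \emph{MFT functional} is
\[
\I^E(\rho)=\sup_G\bigl[\sT_G-\sS_G^E-\|\nabla G\|_\chi^2\bigr]
\]
on $\cR$, and $+\infty$ elsewhere. By Riesz' theorem, for $\rho\in\cR$ it equals the minimum of $\frac14\iint|h|^2$ over all $h\in L^2(\Lambda_T;\R^d)$ such that
\begin{equation}\label{eq:skel}
\partial_t\rho=\Delta\phi(\rho)-\nabla\cdot\bigl(\chi(\rho)E+\sqrt{\chi(\rho)}\,h\bigr).
\end{equation}
Equations are understood weakly; \eqref{eq:skel} means $\sT_G=\sS^E_G+\iint\sqrt{\chi(\rho)}\,h\cdot\nabla G$ for all $G$.

\section{Statement of the Results}\label{sec:results}

The dimension $d\ge1$ is arbitrary. Assumption \eqref{eq:A} is in force everywhere except in Theorem~\ref{thm:sharp}.

\subsection{Properties of the Macroscopic Action}

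\begin{theorem}[Chain rule]\label{thm:chain}
Let $\rho\in\cR$. Then $\vartheta(\rho)\in L^2(0,T;H^1(\Lambda))$. If $\partial_t\rho+\nabla\cdot(\sqrt{\chi(\rho)}\,v)=0$ with $v\in L^2(\Lambda_T;\R^d)$, then for all $t\in[0,T]$
\begin{equation}\label{eq:chain}
\F^V(\rho_t)-\F^V(\rho_0)=\int_0^t\!\int_\Lambda v\cdot\bigl(\nabla\vartheta(\rho)+\sqrt{\chi(\rho)}\,\nabla V\bigr).
\end{equation}
Moreover, $\A^V(\pi)=\I^{-\nabla V}(\pi)$ for every path with $\F^V(\pi_0)<\infty$.
\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:uniq}
If $\rho^1,\rho^2\in\cR$ solve \eqref{eq:skel} with the same $h\in L^2(\Lambda_T;\R^d)$, then $\|\rho^1_t-\rho^2_t\|_{L^1}\le\|\rho^1_0-\rho^2_0\|_{L^1}$ for all $t$.
\end{theorem}

\subsection{Convergence on the Hydrodynamic Scale}

The next theorem is our main result. It holds along any subsequence of $L$. By Theorem~\ref{thm:chain}, the limit is the action \eqref{eq:Amac} when $E=-\nabla V$.

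\begin{theorem}[$\Gamma$-convergence of the action]\label{thm:main}
Let $(\mu_0^L)$ be admissible.
\begin{enumerate}
\item[(a)] Let $P_L$ have initial law $\mu_0^L$, with $\sup_LL^{-d}\A_L^E(P_L)<\infty$. Then $(Q_L)$ is relatively compact, and if $Q_L\to Q$, then
\[
\liminf_{L\to\infty}L^{-d}\A_L^E(P_L)\ge\int\I^E\,dQ .
\]
\item[(b)] Let $\I^E(\rho)<\infty$, and suppose that $\Theta_L\to\rho_0$ in probability under $\mu_0^L$. Then there are Markov processes $P_L$ with initial law $\mu_0^L$ such that $Q_L\to\delta_\rho$ and $L^{-d}\A_L^E(P_L)\to\I^E(\rho)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Convergence of the three terms]\label{thm:terms}
In Theorem~\ref{thm:main}(a), let $E=-\nabla V$ and $Q=\delta_\rho$. Then for all $t\in[0,T]$
\[
\liminf_L\frac{\F_L^V(\mu_t^L)}{L^d}\ge\F^V(\rho_t),\qquad
\liminf_L\frac1{L^d}\int_0^T\Psi_L\ge\cE(\rho),\qquad
\liminf_L\frac1{L^d}\int_0^T\Psi^\star_L\ge\cE^\star_V(\rho).
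\]
If also $L^{-d}\F_L^V(\mu_0^L)\to\F^V(\rho_0)$ and $L^{-d}\A_L^E(P_L)\to\A^V(\rho)$, then all three sequences converge to their lower bounds.
\end{theorem}

\begin{corollary}[Hydrodynamic limit and large deviations]\label{cor}
Consider the reference process.
\begin{enumerate}
\item[(i)] If its initial laws are admissible and $\Theta_L\to\rho_0$ in probability, then $\pi^L$ converges in probability to the unique solution in $\cR$ of $\partial_t\rho=\Delta\phi(\rho)-\nabla\cdot(\chi(\rho)E)$ that starts at $\rho_0$.
\item[(ii)] If in addition the initial configurations are deterministic, then $\pi^L$ satisfies a large deviation principle with speed $L^d$. The good rate function is $\I^E$ on paths starting at $\rho_0$, and $+\infty$ otherwise.
\item[(iii)] With initial law $\nu^V$, the principle holds with good rate function $\F^V(\pi_0)+\I^E(\pi)$.
\end{enumerate}
\end{corollary}

\subsection{Necessity of the Assumption}

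Consider a zero-range process for which $Z$ has a finite, positive radius of convergence $z_c$. By a change of the time unit we may take $z_c>1$. Let $a_c\le\infty$ be the limit of the mean density as $z\uparrow z_c$. As usual, put $\phi=\chi=z_c$ on $[a_c,\infty)$. Define $\F^0$ and $\A^0$ on $\cX$ by the same formulas as before.

\begin{theorem}\label{thm:sharp}
Let $\kappa=0$, $1<z_c<\infty$ and $d\ge2$. Every density $\rho$ on $\Lambda$ is the weak limit of densities $\rho^n$ which, viewed as paths constant in time, satisfy
\[
\A^0(\rho^n)\to0,\qquad \F^0(\rho^n)\le\log Z(1)+\log z_c\int_\Lambda\rho .
\]
The functional $\F^0(\pi_0)+\A^0(\pi)$ fails to be lower semicontinuous at some smooth paths. Hence it is neither a $\Gamma$-limit nor a rate function, however it is extended to singular measures.
\end{theorem}

The mechanism is that mass stored in small, high peaks is frozen at almost no cost. Related pathologies for the KMP process were found by Heydecker \cite{Hey}.

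\subsection{Examples}

For the zero-range process, \eqref{eq:A} is condition \eqref{eq:zrp}. It holds for $g(n)=n^\gamma$ with any $\gamma>0$, for $g(n)=\log(1+n)$ and for $g(n)=e^n-1$. It also holds if $g(n)=n$ for even $n$ and $g(n)=1$ for odd $n$. Of these rates, only $g(n)=n$ satisfies the hypotheses of \cite{KJZ} or \cite{FGH}.

For $\kappa=1$ and $N<\infty$, assumption \eqref{eq:A} is automatic. This includes simple exclusion, partial exclusion $g(n)=n/N$, and any other choice with $0<g(n)<1$ for $0<n<N$. An example with $\kappa=1$ and $N=\infty$ is $g(n)=n/(n+1)$. Its mobility tends to zero at high density.

\section{Regularity of Paths, Chain Rule and Uniqueness}\label{sec:pde}

We write $\iota_\eps$ for a standard mollifier on $\Lambda$, and drop the argument $\rho$ of $\phi,\chi,\vartheta$ where no confusion can arise. For $\rho\in\cX$, let $\mathcal G$ be the closure of $\{\sqrt\chi\,\nabla G:G\in C^\infty(\Lambda_T)\}$ in $L^2(\Lambda_T;\R^d)$.

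\subsection{Regularity in Space}

The following argument is due to Bogachev and R\"ockner \cite{BR} when $\kappa=0$.

\begin{lemma}\label{lem:fisher}
If $\rho\in\cR$, then $\vartheta(\rho)\in L^2(0,T;H^1)$, $\nabla\phi=\sqrt\chi\,\nabla\vartheta$ and $\nabla\vartheta\in\mathcal G$.
\end{lemma}

\begin{proof}
By Riesz' theorem, $\Delta\phi=\nabla\cdot(\sqrt\chi\,y)$ for some $y\in\mathcal G$. Fix a time at which this holds, with $p=\phi(\rho_t)\in L^1$ and $y_t\in L^2$. Put $X(p)=p(1-\kappa p)$ and $p_\eps=(1-\eps)p*\iota_\eps+\eps/2$. Then $\Delta p_\eps=\nabla\cdot Y_\eps$ with $Y_\eps=(1-\eps)(\sqrt{X(p)}\,y_t)*\iota_\eps$. The Cauchy--Schwarz inequality and the concavity of $X$ give $|Y_\eps|^2\le X(p_\eps)\,(|y_t|^2*\iota_\eps)$. Testing with $\log(p_\eps/(1-\kappa p_\eps))$ yields
\[
\int\frac{|\nabla p_\eps|^2}{X(p_\eps)}\le\int|y_t|^2 .
\]
Letting $\eps\to0$, we get $\vartheta(\rho)\in L^2(0,T;H^1)$ with $\|\nabla\vartheta\|_2\le\|y\|_2$. Hence $\nabla\phi=\sqrt\chi\,\nabla\vartheta$, so $y$ is the orthogonal projection of $\nabla\vartheta$ onto $\mathcal G$. The inequality between the norms forces $\nabla\vartheta=y$.
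\end{proof}

\subsection{Renormalisation}

The next proposition is the key analytic step. Its proof follows Br\'ezis' derivation of the chain rule by Moreau--Yosida regularisation \cite{Bre}. The difficulty is that the flux is only integrable. It is overcome by the weighted estimate \eqref{eq:cacc}.

\begin{proposition}\label{prop:ren}
Let $\rho\in\cR$ solve $\partial_t\rho+\nabla\cdot J=0$, where $J=\sqrt\chi\,v$ and $v\in L^2$. Let $b$ be continuous and piecewise $C^2$ on $[0,\infty)$, and constant on $[K_0,\infty)$ for some $K_0<N$. Let $B'=b$. Then for all $w\in C^\infty(\Lambda)$ and $t\in[0,T]$
\begin{equation}\label{eq:ren}
\int_\Lambda wB(\rho_t)-\int_\Lambda wB(\rho_0)=\int_0^t\!\int_\Lambda J\cdot\nabla\bigl(w\,b(\rho)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Put $U=\sqrt{\phi(\rho)}$. By Lemma~\ref{lem:fisher}, $U\in L^2(0,T;H^1)$, and $J=U\tilde v$ with $\tilde v\in L^2$. For $K<N$, the truncation $\rho\wedge K$ is a Lipschitz function of $U$, and its gradient vanishes where $U^2\ge\phi(K)$. In particular $|J|\,|\nabla(\rho\wedge K_0)|$ is integrable.

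We can write $b(a)=b(0)+\int_{(0,K_0]}(a\wedge K)\,\gamma(dK)$ with a finite signed measure $\gamma$. For constant $b$, \eqref{eq:ren} is the continuity equation. By linearity and Fubini's theorem, it therefore suffices to treat $w>0$ and
\[
b(a)=a\wedge K,\qquad B(a)=\max_{0\le x\le K}\bigl(xa-x^2/2\bigr).
\]
For $\eps>0$ and a non-negative $\sigma\in L^1(\Lambda)$, define
\[
\mathcal B_\eps(\sigma)=\max\Bigl\{\int w\bigl(\zeta\sigma-\tfrac12\zeta^2-\tfrac\eps2|\nabla\zeta|^2\bigr):\ \zeta\in H^1,\ 0\le\zeta\le K\Bigr\}.
\]
Approximating $\sigma\wedge K$ by smooth functions shows that $\mathcal B_\eps(\sigma)\to\int wB(\sigma)$ as $\eps\to0$. There is a unique maximiser $\zeta$, and for every competitor $\zeta'$
\begin{equation}\label{eq:VI}
\eps\int w\,\nabla\zeta\cdot\nabla(\zeta'-\zeta)\ge\int w(\sigma-\zeta)(\zeta'-\zeta).
\end{equation}

\emph{Step 1: a Caccioppoli inequality.} Let $\psi\in H^1\cap L^\infty$, and take $\zeta'=\zeta+\tau\psi^2(K-\zeta)$ with $\tau>0$ small. Since $(\sigma-\zeta)(K-\zeta)\ge-K^2\one_{\{\sigma<K\}}$, inequality \eqref{eq:VI} gives
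\[
\int w\psi^2|\nabla\zeta|^2\le2K\int w|\psi||\nabla\zeta||\nabla\psi|+\frac{K^2}\eps\int_{\{\sigma<K\}}w\psi^2 .
\]
By Young's inequality and truncation, for all $\psi\in H^1$,
\begin{equation}\label{eq:cacc}
\int w\psi^2|\nabla\zeta|^2\le4K^2\int w|\nabla\psi|^2+\frac{2K^2}\eps\int_{\{\sigma<K\}}w\psi^2 .
\end{equation}

\emph{Step 2: the chain rule for $\mathcal B_\eps$.} Let $\zeta_s$ be the maximiser for $\sigma=\rho_s$. By \eqref{eq:cacc},
\[
\|\psi\nabla(w\zeta_s)\|_2\le C_\eps\|\psi\|_{H^1}\qquad\text{for all }\psi\in H^1\text{ and all }s .
\]
By translation invariance of the $H^1$ norm, the same bound holds for $(w\zeta_s)*\iota_\delta$. Test the continuity equation with this function and let $\delta\to0$. For all $s,t_1,t_2$ we obtain
\begin{equation}\label{eq:test}
\langle\rho_{t_2}-\rho_{t_1},w\zeta_s\rangle=\int_{t_1}^{t_2}\!\int_\Lambda U_\tau\tilde v_\tau\cdot\nabla(w\zeta_s)\,du\,d\tau .
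\end{equation}
The inner integral is a bounded bilinear form in $(U_\tau,\tilde v_\tau)\in H^1\times L^2$, uniformly in $s$. By the definition of $\mathcal B_\eps$,
\[
\langle\rho_t-\rho_s,w\zeta_s\rangle\le\mathcal B_\eps(\rho_t)-\mathcal B_\eps(\rho_s)\le\langle\rho_t-\rho_s,w\zeta_t\rangle .
\]
Thus $t\mapsto\mathcal B_\eps(\rho_t)$ is absolutely continuous. Let $s$ be a point of differentiability which is also an $L^2$-Lebesgue point of $\tau\mapsto(U_\tau,\tilde v_\tau)\in H^1\times L^2$. Divide the first inequality by $t-s$, use \eqref{eq:test}, and let $t\to s$ from both sides. This identifies the derivative, and we get
\begin{equation}\label{eq:Beps}
\mathcal B_\eps(\rho_t)-\mathcal B_\eps(\rho_0)=\int_0^t\!\int_\Lambda U_s\tilde v_s\cdot\nabla(w\zeta_s)\,du\,ds .
\end{equation}

\emph{Step 3: the limit $\eps\to0$.} Fix a time with $U\in H^1$, and put $\bar\zeta=\rho\wedge K$. Take $\zeta'=\bar\zeta$ in \eqref{eq:VI} and use $(\rho-\zeta)(\bar\zeta-\zeta)\ge(\bar\zeta-\zeta)^2$. This gives
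\[
\int w(\bar\zeta-\zeta)^2+\eps\int w|\nabla\zeta|^2\le\eps\int w\,\nabla\zeta\cdot\nabla\bar\zeta .
\]
Hence $\int w|\nabla\zeta|^2\le\int w|\nabla\bar\zeta|^2$ and $\zeta\to\bar\zeta$ in $L^2$. It follows that $\zeta\to\bar\zeta$ strongly in $H^1$.

Now let $M\ge\sqrt{\phi(K)}$. The function $\psi=(U-M)_+$ vanishes on $\{\rho<K\}$, so the last term of \eqref{eq:cacc} is zero. Therefore
\[
\|(U-M)_+\nabla\zeta\|_2\le C\|\one_{\{U>M\}}\nabla U\|_2\qquad\text{uniformly in }\eps .
\]
Write $U=U\wedge M+(U-M)_+$ and note that $(U-M)_+\nabla\bar\zeta=0$. Letting $\eps\to0$ and then $M\to\infty$, we find $U\nabla(w\zeta)\to U\nabla(w\bar\zeta)$ in $L^2(\Lambda)$. The choice $M=\sqrt{\phi(K)}$ gives $\|U\nabla(w\zeta)\|_2\le C\|U\|_{H^1}$, with $C$ independent of $\eps$ and of time. Dominated convergence in \eqref{eq:Beps} now yields \eqref{eq:ren}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:chain} and~\ref{thm:uniq}}

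\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Apply \eqref{eq:ren} with $w=1$ and $b_n=(-n)\vee f'\wedge n$. Choose the primitive $B_n$ that vanishes at the zero of $f$, so that $B_n\uparrow f$. We have
\[
J\cdot\nabla b_n(\rho)=v\cdot\nabla\vartheta\,\one_{\{|f'(\rho)|<n\}},
\]
and $\nabla\vartheta=0$ almost everywhere on $\{\rho\in\{0,N\}\}$. Monotone and dominated convergence give \eqref{eq:chain} for $V=0$. The term with $V$ is the continuity equation tested with $V$.

For the last claim, both functionals are infinite unless $\rho\in\cR$, so let $\rho\in\cR$. By Lemma~\ref{lem:fisher}, $y=\nabla\vartheta+\sqrt\chi\,\nabla V$ lies in $\mathcal G$ and $\sS_G^{-\nabla V}=-\iint\sqrt\chi\,y\cdot\nabla G$. Thus $\cE^\star_V=\frac12\|y\|_2^2$. If $\cE=\infty$, both functionals are again infinite. Otherwise $\sT_G=\iint\sqrt\chi\,v\cdot\nabla G$ for some $v\in\mathcal G$, and $\cE=\frac12\|v\|_2^2$. By \eqref{eq:chain}, $\A^V=\frac14\|v+y\|_2^2=\I^{-\nabla V}$.
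\end{proof}

The next proof uses Otto's $L^1$ method for $\frac12$-H\"older coefficients \cite{Otto}. As in \cite{FG}, the entropy dissipation controls the error made by cutting off large densities.

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
Each $\rho^k$ has the flux $J^k=\sqrt\chi\,v^k$ with $v^k=-\nabla\vartheta+\sqrt\chi\,E+h\in L^2$. Fix $M$, and put $K_1=(f')^{-1}(M)$ and $K=(f')^{-1}(M+1)$. Let $b=1$ on $[0,K_1]$, $b=M+1-f'$ on $[K_1,K]$, and $b=0$ beyond $K$. Let $B(a)=\int_0^ab$. By Proposition~\ref{prop:ren}, the bounded functions $\sigma^k=B(\rho^k)\in L^2(0,T;H^1)$ satisfy $\partial_t\sigma^k+\nabla\cdot\tilde J^k=R^k$, where
\[
\tilde J^k=-\phi'(\rho^k\wedge K)\nabla\sigma^k+(b\chi)(\rho^k)E+(b\sqrt\chi)(\rho^k)h,\qquad
R^k=-v^k\cdot\nabla\vartheta(\rho^k)\one_{\{K_1<\rho^k<K\}}.
\]
Note that $\tilde J^k\in L^2$, and that $R^k\to0$ in $L^1$ as $M\to\infty$.

On $[0,K_1]$ we have $B(a)=a$. On $[K_1,K]$ we have $b(a)\ge c(K-a)$, hence $|B(a)-B(a')|\ge\frac c2|a-a'|^2$. Each coefficient $\beta\in\{\phi'(\cdot\wedge K),\,b\chi,\,b\sqrt\chi\}$ is $\frac12$-H\"older on $[0,K_1]$, Lipschitz on $[K_1,K]$ and constant beyond $K$. Consequently
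\[
|\beta(a)-\beta(a')|^2\le C_M|B(a)-B(a')|\qquad\text{for all }a,a'.
\]
Put $y=\sigma^1-\sigma^2$. Since $\phi'$ is bounded below on $[0,K]$, Young's inequality gives
\[
\nabla y\cdot(\tilde J^1-\tilde J^2)\le C_M|y|\bigl(1+|\nabla\sigma^2|^2+|h|^2\bigr).
\]
Let $j_\delta(y)=\sqrt{y^2+\delta^2}$. Mollifying the equation for $y$ in space and passing to the limit, we obtain
\[
\int j_\delta(y_t)-\int j_\delta(y_0)=\int_0^t\!\int_\Lambda\Bigl(j_\delta''(y)\nabla y\cdot(\tilde J^1-\tilde J^2)+j_\delta'(y)(R^1-R^2)\Bigr).
\]
The function $|y|j_\delta''(y)$ is bounded by $1$ and tends to zero pointwise as $\delta\to0$. Hence $\|y_t\|_1\le\|y_0\|_1+\|R^1\|_1+\|R^2\|_1$. Finally $B(a)\uparrow a$ as $M\to\infty$.
\end{proof}

\section{Proofs of the Limit Theorems}\label{sec:proofs}

\subsection{Estimates in Terms of the Dirichlet Form}

In this subsection, $\mu$ is a probability measure on configurations with at most $C_{\rm tot}L^d$ particles. For any two sites $i\ne j$ define
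\[
D_{ij}=\sum_{\eta:\,c_{ij}(\eta)>0}\Bigl(\sqrt{\mu(\eta)c_{ij}(\eta)}-\sqrt{\mu(\eta^{ij})c_{ji}(\eta^{ij})}\Bigr)^2,\qquad
\fD(\mu)=L^{2-d}\sum_{i}\sum_{k=1}^dD_{i,i+e_k}.
\]
Also let $m(\eta)=L^{-d}\sum_ig(\eta(i))$ and $m_K(\eta)=L^{-d}\sum_ig(\eta(i))\one_{\{\eta(i)>K\}}$, so that
\begin{equation}\label{eq:m}
m\le\max_{n\le K}g(n)+m_K .
\end{equation}

The following lemma is in the spirit of the Hoffmann-Ostenhof inequality for many-body wave functions \cite{HO}. In \cite{GH2}, the Sobolev inequality is instead applied to coarse-grained configurations, on a hierarchy of scales.

\begin{lemma}[Uniform integrability]\label{lem:UI}
There is $C=C(d,g,C_{\rm tot})$ such that for all $K\ge1$
\[
\mu(m_K)\le CK^{-1/(d+1)}\bigl(1+\fD(\mu)\bigr).
\]
\end{lemma}

\begin{proof}
If $\kappa=1$, then $m_K\le C_{\rm tot}/K$. Let $\kappa=0$. For $\xi\in\Omega_L$, define a function on $\TL$ by
\[
\psi_\xi(i)=\sqrt{\mu(\xi+\delta_i)\,g(\xi(i)+1)},
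\]
where $\xi+\delta_i$ is $\xi$ with one more particle at $i$. Then
\begin{equation}\label{eq:psi}
D_{ij}=\sum_\xi\bigl(\psi_\xi(i)-\psi_\xi(j)\bigr)^2,\qquad
\mu(m_K)=\sum_\xi L^{-d}\sum_i\psi_\xi(i)^2\one_{\{\xi(i)\ge K\}},
\end{equation}
and $\mu(m)=\sum_\xi L^{-d}\sum_i\psi_\xi(i)^2$. If $\psi_\xi\not\equiv0$, the set $\{i:\xi(i)\ge K\}$ contains at most a fraction $C_{\rm tot}/K$ of the sites. We use H\"older's inequality and the discrete Sobolev inequality with exponent $2+2/d$, whose constant does not depend on $L$. They give
\[
L^{-d}\sum_i\psi_\xi(i)^2\one_{\{\xi(i)\ge K\}}\le CK^{-\frac1{d+1}}\Bigl(L^{-d}\sum_i\psi_\xi(i)^2+L^{2-d}\sum_{i,k}\bigl(\psi_\xi(i+e_k)-\psi_\xi(i)\bigr)^2\Bigr).
\]
Summing over $\xi$, we get $\mu(m_K)\le CK^{-1/(d+1)}(\mu(m)+\fD(\mu))$. With one large fixed $K$ and \eqref{eq:m}, this yields $\mu(m)\le C+\fD(\mu)$. Substituting back proves the lemma.
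\end{proof}

\begin{lemma}[Long jumps]\label{lem:move}
For $y\ne0$ we have $L^{-d}\sum_i\sqrt{D_{i,i+y}}\le2|y|_1L^{-1}\sqrt{\fD(\mu)}$.
\end{lemma}

\begin{proof}
It suffices to show that $\sqrt{D_{ij}}\le2\sum_e\sqrt{D_e}$, where $e$ runs over the edges of a self-avoiding path from $i$ to $j$. The claim then follows by averaging over translations and using Cauchy--Schwarz. For $\kappa=0$, the path bound is the triangle inequality in \eqref{eq:psi}.

For $\kappa=1$ we reduce to the classical argument for simple exclusion \cite{KOV}. Given $\eta\sim\mu$, let $\sigma(x)\in\{0,1\}$ be independent with means $g(\eta(x))$. Let $\tilde\mu$ be the law of $(\xi,\sigma)=(\eta-\sigma,\sigma)$. Let $T_{ij}$ exchange $\sigma(i)$ and $\sigma(j)$ and leave $\xi$ fixed. If $\sigma(i)=1$ and $\sigma(j)=0$, then
\[
\tilde\mu(\xi,\sigma)=\mu(\eta)c_{ij}(\eta)\Pi,\qquad \tilde\mu(\xi,T_{ij}\sigma)=\mu(\eta^{ij})c_{ji}(\eta^{ij})\Pi,
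\]
where $\Pi$ is the conditional probability of $(\sigma(x))_{x\ne i,j}$ given $\eta$. These probabilities sum to one, so $\|\sqrt{\tilde\mu}-T_{ij}\sqrt{\tilde\mu}\|^2_{\ell^2}=2D_{ij}$. The isometry $T_{ij}$ is a product of exchanges along the path, each edge being used at most twice. The triangle inequality finishes the proof.
\end{proof}

Let $\ell=\lfloor\sqrt L\rfloor$, $\Gamma_x=x+\{0,\dots,\ell-1\}^d$ and $n_L=\ell^d$. Write $\eta^\ell(x)$, $g^\ell(x)$ and $c_e^\ell(x)$ for the averages over $i\in\Gamma_x$ of $\eta(i)$, $g(\eta(i))$ and $c_{i,i+e}(\eta)$, where $|e|=1$. The next lemma takes the place of the one-block and two-block estimates of \cite{GPV}.

\begin{lemma}[Local equilibrium]\label{lem:LE}
Suppose that $\F_L^0(\mu_L)\le CL^d$ and $\fD(\mu_L)\le C$. Let $\eta\sim\mu_L$, and let $x\in\TL$ be uniform and independent of $\eta$. Then $\eta^\ell(x)$ and $g^\ell(x)$ are uniformly integrable. If $|y_L|/L\to0$, then in probability
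\[
g^\ell(x)-\phi(\eta^\ell(x))\to0,\qquad c_e^\ell(x)-\chi(\eta^\ell(x))\to0,\qquad \eta^\ell(x)-\eta^\ell(x+y_L)\to0 .
\]
\end{lemma}

\begin{proof}
By the entropy inequality and \eqref{eq:A}, and by Lemma~\ref{lem:UI},
\begin{equation}\label{eq:tails}
\lim_{K\to\infty}\sup_L\bE\bigl[(\eta(x)+g(\eta(x)))\one_{\{\eta(x)>K\}}\bigr]=0 .
\end{equation}
This gives the uniform integrability.

Let $\mathsf p$ and $\mathsf p'$ be the empirical distributions of the occupation numbers in $\Gamma_x$ and $\Gamma_{x+y_L}$. For $0\le k<N$, put $\mathsf a_k(\mathsf p)=\mathsf p(k+1)g(k+1)$ and $\mathsf b_k(\mathsf p)=\mathsf p(k)g_2(k)$. Fix $k,l<N$ and consider
\[
Y=\mathsf a_k(\mathsf p)\mathsf b_l(\mathsf p')-\mathsf b_k(\mathsf p)\mathsf a_l(\mathsf p').
\]
This function is bounded, and changes by $O(1/n_L)$ when one particle is moved. Up to $O(1/n_L)$, it equals $n_L^{-2}\sum Y_{ij}$, the sum being over $i\in\Gamma_x$ and $j\in\Gamma_{x+y_L}$ with $i\neq j$, where
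\[
Y_{ij}=c_{ij}\one_{\{\eta(i)=k+1,\,\eta(j)=l\}}-c_{ji}\one_{\{\eta(i)=k,\,\eta(j)=l+1\}} .
\]
A change of variables and Cauchy--Schwarz give
\begin{equation}\label{eq:ibp}
\begin{split}
\mu_L(YY_{ij})&=\sum_{\eta:\,\eta(i)=k+1,\ \eta(j)=l}\bigl[\mu_L(\eta)c_{ij}(\eta)Y(\eta)-\mu_L(\eta^{ij})c_{ji}(\eta^{ij})Y(\eta^{ij})\bigr]\\
&\le C_{k,l}\bigl(\sqrt{D_{ij}}+n_L^{-1}\bigr).
\end{split}
\end{equation}
Average over $i,j$ and $x$. By Lemma~\ref{lem:move}, $\bE Y^2\le C_{k,l}(n_L^{-1}+(\ell+|y_L|)/L)\to0$.

By \eqref{eq:tails} the laws of $(\mathsf p,\mathsf p')$ are tight, and every limit satisfies
\[
\mathsf a(\mathsf p)\otimes\mathsf b(\mathsf p')=\mathsf b(\mathsf p)\otimes\mathsf a(\mathsf p')\qquad\text{almost surely.}
\]
For a probability vector, $\mathsf a$ and $\mathsf b$ cannot both vanish. If $\mathsf b(\mathsf p')=0$, it follows that $\mathsf b(\mathsf p)=0$, so $\mathsf p=\mathsf p'=\delta_N$. Otherwise $\mathsf a(\mathsf p)=z\,\mathsf b(\mathsf p)$ for some $z\ge0$. Then $\mathsf b(\mathsf p)\neq0$, and hence also $\mathsf a(\mathsf p')=z\,\mathsf b(\mathsf p')$. In both cases $\mathsf p=\mathsf p'=\nu_a$ for a random $a$. By \eqref{eq:tails} again, $(\eta^\ell(x),g^\ell(x),\eta^\ell(x+y_L))$ converges in law along the subsequence to $(a,\phi(a),a)$. This proves the first and third claims, and the second if $\kappa=0$.

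If $\kappa=1$, then $g^\ell(1-g^\ell)-c_e^\ell$ equals
\[
Y'=n_L^{-2}\sum_{i,j\in\Gamma_x}g(\eta(i))\bigl[g(\eta(i+e))-g(\eta(j))\bigr].
\]
For $j\notin\{i,i+e\}$ the summand is $g(\eta(i))(c_{i+e,j}-c_{j,i+e})$, by \eqref{eq:grad}. Its first factor is unchanged by a jump between $i+e$ and $j$. The computation \eqref{eq:ibp} therefore applies, with the sum now over all $\eta$, and gives $\bE(Y')^2\to0$.
\end{proof}

\subsection{Compactness and the Lower Bound}\label{sec:lower}

Throughout this subsection $(P_L)$ is as in Theorem~\ref{thm:main}(a). We use the entropy inequality in the following form: if $\int e^{X_k}dP'\le1$ for $k=1,\dots,n$, then
\begin{equation}\label{eq:ent}
\int\max_kX_k\,dP\le\cH(P|P')+\log n .
\end{equation}
Let $\mathcal L_t^E$ be the reference generator, and put $\cN_t^EF=e^{-F}\mathcal L_t^Ee^F$. If $F_t(\eta)$ is $C^1$ in time, then
\[
X^E(F)=F_T(\eta_T)-F_0(\eta_0)-\int_0^T(\partial_tF_t+\cN_t^EF_t)(\eta_t)\,dt
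\]
satisfies $\int e^{X^E(F)}dP^E_{L,\mu}=1$. No integrability condition is needed, since the state space is finite once the particle number is fixed. Let $P_L^*=P^0_{L,\nu^0}$, which is invariant under time reversal. As in the forward-backward method of \cite{LZ}, we average $X^0(F)$ with its time reversal. Cauchy--Schwarz then gives
\begin{equation}\label{eq:rev}
\int\exp\Bigl(-\int_0^T\cN^0F_t(\eta_t)\,dt\Bigr)dP_L^*\le1 .
\end{equation}

For $G\in C^\infty(\Lambda_T)$ let $\tilde G_t(\eta)=\sum_iG_t(i/L)\eta(i)$, and put $\hat\chi_{i,k}=\frac12(c_{i,i+e_k}+c_{i+e_k,i})$. A Taylor expansion, \eqref{eq:grad} and a summation by parts give
\begin{equation}\label{eq:exp}
L^{-d}\cN_t^E\tilde G_t=L^{-d}\sum_i\Bigl[g(\eta(i))\Delta G+\sum_k\hat\chi_{i,k}(E_k+\partial_kG)\partial_kG\Bigr]+o(1)\,m(\eta).
\end{equation}
Here $G$ and $E$ are evaluated at $(t,i/L)$, and $o(1)$ is uniform in $t$ and $\eta$.

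\begin{lemma}\label{lem:apriori}
Let $\bar\mu_L=T^{-1}\int_0^T\mu_t^L\,dt$. The quantities $L^{-d}\cH(P_L|P_L^*)$, $L^{-d}\F_L^0(\bar\mu_L)$, $\fD(\bar\mu_L)$ and $\bar\mu_L(m)$ are bounded uniformly in $L$.
\end{lemma}

\begin{proof}
Use \eqref{eq:ent} and \eqref{eq:rev} with $F=\frac12\log(\delta+\bar\mu_L/\nu^0)$. Letting $\delta\to0$ gives
\[
TL^d\fD(\bar\mu_L)\le\cH(P_L|P_L^*)=\F_L^0(\mu_0^L)+\A_L^0(P_L).
\]
Inequality \eqref{eq:fen} implies $\sH(q|p)\le2\sH(q|pe^x)+p(e^x-1)^2$. By \eqref{eq:gir}, therefore,
\[
\A_L^0(P_L)\le2\A_L^E(P_L)+CL^d\bar\mu_L(m).
\]
By Lemma~\ref{lem:UI} and \eqref{eq:m}, $\bar\mu_L(m)\le C_\eps+\eps\fD(\bar\mu_L)$ for every $\eps>0$. All terms are finite, so a small $\eps$ closes the estimate. Finally, $\F_L^0(\bar\mu_L)\le\sup_t\F_L^0(\mu_t^L)\le\cH(P_L|P_L^*)$.
\end{proof}

\begin{lemma}\label{lem:tight}
The sequence $(Q_L)$ is relatively compact. Every limit point is concentrated on continuous paths with $\sup_t\F^0(\pi_t)<\infty$.
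\end{lemma}

\begin{proof}
Write $\nabla^{ij}G=G(j/L)-G(i/L)$. For smooth $G$ we have
\begin{equation}\label{eq:dynkin}
\langle\pi_t^L,G_t\rangle-\langle\pi_0^L,G_0\rangle-\int_0^t\langle\pi_s^L,\partial_sG_s\rangle ds=\int_0^tL^{-d}\sum_{|i-j|=1}\lambda_s(i,j)\nabla^{ij}G_s\,ds+\mathsf M_t ,
\end{equation}
where $\mathsf M$ is a martingale. By \eqref{eq:fen} with $x=1$ and Lemma~\ref{lem:apriori},
\[
\bE\,\mathsf M_T^2\le CL^{-2d-2}\,\bE\int_0^T\sum\lambda\,dt\le CL^{-d}.
\]
Now let $G$ be independent of time. For $A>0$, use \eqref{eq:fen} with $x=\pm A\nabla^{ij}G$, together with \eqref{eq:exp}. This gives
\[
L^{-d}\Bigl|\sum\lambda\nabla^{ij}G\Bigr|\le A^{-1}L^{-d}\sum\sH(\lambda|r^0)+C_{A,G}\,m(\eta).
\]
By \eqref{eq:m}, Lemmas~\ref{lem:UI} and~\ref{lem:apriori}, and Doob's inequality,
\[
\limsup_L\bE\sup_{|t-s|\le\delta}|\langle\pi_t^L-\pi_s^L,G\rangle|\le\frac CA+C_{A,G}\Bigl(\delta\max_{n\le K}g(n)+K^{-1/(d+1)}\Bigr).
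\]
Let $\delta\to0$, then $K\to\infty$, then $A\to\infty$. Since the mass is bounded, this proves tightness and the continuity of the limit paths.

Next apply \eqref{eq:ent} with $P'=P_L^*$ and
\[
X_k=L^d\langle\pi^L_{t_k},\varphi_k\rangle-\sum_i\log\bigl(Z(e^{\varphi_k(i/L)})/Z(1)\bigr).
\]
Divide by $L^d$ and let $L\to\infty$. Then let $(t_k,\varphi_k)$ exhaust a countable dense set. By \eqref{eq:F}, $\int\sup_t\F^0(\pi_t)\,dQ<\infty$.
\end{proof}

Suppose now that $Q_L\to Q$. By Skorokhod's theorem we may realise all the $\pi^L$, and a path $\rho$ with law $Q$, on one probability space so that $\pi^L\to\rho$ almost surely. Block averages are functions of $\pi^L$. We regard them as step functions of $(t,u)\in\Lambda_T$, by evaluating them at $\eta=\eta_t$ and $x=\lfloor Lu\rfloor$. Let $\hat\chi_k^\ell(x)$ be the average of $\hat\chi_{i,k}$ over $i\in\Gamma_x$.

\begin{proposition}\label{prop:strong}
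In $L^1$ with respect to probability, time and space,
\[
\eta^\ell\to\rho,\qquad g^\ell\to\phi(\rho),\qquad \hat\chi^\ell_k\to\chi(\rho).
\]
In particular $\rho\in\cX$ almost surely. For every smooth $G$, in $L^1$ of the probability space,
\begin{equation}\label{eq:conv}
L^{-d}\int_0^T\cN_t^E\tilde G_t(\eta_t)\,dt\longrightarrow\sS_G^E(\rho)+\|\nabla G\|_\chi^2 ,
\end{equation}
and the same holds with $E$ replaced by $0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:apriori}, Lemma~\ref{lem:LE} applies to $\bar\mu_L$. The shifts $y_L$ there are arbitrary, so
\[
\lim_{\eps\to0}\limsup_L\|\eta^\ell-\eta^\ell*\iota_\eps\|_{L^1}=0 .
\]
For fixed $\eps$ we have $\eta^\ell*\iota_\eps\to\rho*\iota_\eps$ boundedly and almost everywhere. Also $\rho*\iota_\eps\to\rho$ in $L^1$. Hence $\eta^\ell\to\rho$ in $L^1$.

By Lemma~\ref{lem:LE} and the continuity of $\phi$ and $\chi$, we get $g^\ell\to\phi(\rho)$ and $c_e^\ell\to\chi(\rho)$ in measure. Since $c_e^\ell\le g^\ell$ and $g^\ell$ is uniformly integrable, both limits hold in $L^1$. So does the third, because $2\hat\chi_k^\ell(x)=c^\ell_{e_k}(x)+c^\ell_{-e_k}(x+e_k)$. Finally, replacing $g(\eta(i))$ and $\hat\chi_{i,k}$ in \eqref{eq:exp} by their block averages costs $o(1)m$. This gives \eqref{eq:conv}.
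\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Compactness is Lemma~\ref{lem:tight}. Let $G^1=0,G^2,\dots$ be smooth functions that are dense in $C^2(\Lambda_T)$. By \eqref{eq:ent}, \eqref{eq:rev}, \eqref{eq:conv} and Lemma~\ref{lem:apriori},
\[
\int\max_{k\le n}\bigl[-\sS^0_{G^k}-\|\nabla G^k\|_\chi^2\bigr]dQ\le C .
\]
As $n\to\infty$ the integrand increases to $\frac12\cE_0^\star$, so $Q(\cR)=1$. In the same way, \eqref{eq:ent} with $P'=P^E_{L,\mu_0^L}$ and $X_k=X^E(\tilde G^k)$ gives
\[
\int\max_{k\le n}\bigl[\sT_{G^k}-\sS^E_{G^k}-\|\nabla G^k\|_\chi^2\bigr]dQ\le\liminf_LL^{-d}\A_L^E(P_L).
\]
On $\cR$ this integrand increases to $\I^E$.
\end{proof}

\subsection{Recovery Sequences}

As in the weak convergence approach to large deviations \cite{BDM,FG}, the limit of the controlled process is identified through uniqueness for \eqref{eq:skel}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
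Call the target path $\rho^*$. Let it solve \eqref{eq:skel} with $\I^E(\rho^*)=\frac14\iint|h|^2$. Choose $h_t^L(x)\in\R^d$, for $x\in\TL$, continuous in $t$, such that $|h^L|\le L^{1/4}$ and the associated step functions converge to $h$ in $L^2(\Lambda_T)$. Define the feedback field
\[
W_{i,k}(t,\eta)=\frac1{n_L}\sum_{x:\,i\in\Gamma_x}\frac{h^L_{t,k}(x)}{\bigl(\hat\chi_k^\ell(x)+L^{-1/2}\bigr)^{1/2}} .
\]
Then $|W|\le L^{1/2}$. By Jensen's inequality, for every configuration,
\begin{equation}\label{eq:jensen}
\sum_i\hat\chi_{i,k}W_{i,k}^2\le\sum_x\frac{\hat\chi_k^\ell(x)\,h_{t,k}^L(x)^2}{\hat\chi_k^\ell(x)+L^{-1/2}}\le\sum_xh_{t,k}^L(x)^2 .
\end{equation}
Let $P_L$ be the Markov process, started from $\mu_0^L$, in which the reference rate of the jump $i\to i+e_k$ is multiplied by $e^{W_{i,k}/2L}$, and that of the jump $i+e_k\to i$ by $e^{-W_{i,k}/2L}$. We have $\sH(re^x|r)=\frac12rx^2(1+O(x))$. Thus \eqref{eq:gir} and \eqref{eq:jensen} give
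\begin{equation}\label{eq:cost}
L^{-d}\A_L^E(P_L)=\frac{1+o(1)}4\,\bE\int_0^TL^{-d}\sum_{i,k}\hat\chi_{i,k}W_{i,k}^2\,dt\le\I^E(\rho^*)+o(1).
\end{equation}

The results of Section~\ref{sec:lower} now apply. Take a convergent subsequence, realised as in Proposition~\ref{prop:strong}, with limit $\rho\in\cR$. The integrand on the right of \eqref{eq:dynkin} equals
\[
L^{-d}\sum_i\Bigl[g(\eta(i))\Delta G+\sum_k\hat\chi_{i,k}(E_k+W_{i,k})\partial_kG\Bigr]+o(1)\,L^{-d}\sum_{i,k}\hat\chi_{i,k}(1+|W_{i,k}|).
\]
The error vanishes in the mean, by \eqref{eq:jensen} and Lemma~\ref{lem:apriori}. After integration in time, the terms without $W$ converge to $\sS_G^E(\rho)$. Exchanging the sums, the term with $W$ becomes
\[
L^{-d}\sum_{x,k}h^L_{t,k}(x)\,\frac{\hat\chi_k^\ell(x)}{\bigl(\hat\chi_k^\ell(x)+L^{-1/2}\bigr)^{1/2}}\,\bigl(\partial_kG_t(x/L)+o(1)\bigr).
\]
The fraction differs from $(\hat\chi_k^\ell)^{1/2}$ by at most $L^{-1/4}$. By Proposition~\ref{prop:strong} it converges to $\sqrt{\chi(\rho)}$ in $L^2$. So the time integral of this term converges to $\iint\sqrt{\chi(\rho)}\,h\cdot\nabla G$.

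Using a countable dense set of $G$, we conclude that almost surely $\rho$ solves \eqref{eq:skel} with the control $h$, and $\rho_0=\rho_0^*$. Theorem~\ref{thm:uniq} gives $\rho=\rho^*$. Thus $Q_L\to\delta_{\rho^*}$. The actions converge by \eqref{eq:cost} and part (a).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:terms}}

The lower bounds follow by duality, as in \cite{KJZ}, with Proposition~\ref{prop:strong} supplying the limits. The bound on the free energy comes from \eqref{eq:ent} and \eqref{eq:F}. In the definition of $\Psi_L$, choose $x=\frac12(\tilde G_t(\eta')-\tilde G_t(\eta))$ and use $2\sqrt{pp'}\le p+p'$. By \eqref{eq:dynkin},
\[
L^{-d}\int_0^T\Psi_L\ge\bE\,\sT_G(\pi^L)-\frac12\,\bE\int_0^TL^{-d}\sum_{i,k}\hat\chi_{i,k}(\partial_kG)^2dt-o(1).
\]
The right side tends to $\sT_G(\rho)-\frac12\|\nabla G\|_\chi^2$. For $\Psi^\star_L$, the inequality $(\sqrt p-\sqrt{p'})^2\ge p(1-e^x)+p'(1-e^{-x})$ gives
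\[
\Psi_L^\star(t)\ge-2\mu_t^L\bigl(\cN_t^E(-\tilde G_t/2)\bigr).
\]
By \eqref{eq:conv}, the rescaled time integral of the right side tends to $\sS_G^E(\rho)-\frac12\|\nabla G\|_\chi^2$. Now take the supremum over $G$ in both bounds.

For the convergence we need the splitting of \cite{MN,MPR,KJZ}. For a general observed process it is an inequality:
\begin{equation}\label{eq:split}
2\A_L^E(P_L)\ge\F_L^V(\mu_T^L)-\F_L^V(\mu_0^L)+\int_0^T(\Psi_L+\Psi_L^\star)\,dt .
\end{equation}
To prove it, note that \eqref{eq:gir} and Jensen's inequality give $\A_L^E(P_L)\ge\int_0^T\sum[\sH(q|p)+\sH(q'|p')]\,dt$. For $p,p'>0$,
\[
\sH(q|p)+\sH(q'|p')=\bigl[\sH(q|\sqrt{pp'})+\sH(q'|\sqrt{pp'})\bigr]+\tfrac12\jmath\log\frac{p'}p+\bigl(\sqrt p-\sqrt{p'}\bigr)^2 .
\]
By \eqref{eq:fen}, the bracket dominates the corresponding summand of $\frac12\Psi_L$. For almost every $t$, a state with $\mu_t^L(\eta)=0$ has $\partial_t\mu^L_t(\eta)=0$ and no outflow, hence no inflow. So the identity remains true for pairs with $pp'=0$, if the middle term is read as zero. The identity also shows that the positive part of $\jmath\log(p'/p)$ is integrable in time.

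Let $u=\mu_t^L/\nu^V$, so that $p'/p=u(\eta')/u(\eta)$. For $\delta>0$, summing over the finite state space on the left,
\[
\frac d{dt}\sum_\eta\nu^V(u+\delta)\log(u+\delta)=\sum\jmath\log\frac{u(\eta')+\delta}{u(\eta)+\delta}.
\]
Each term on the right is at most $(\jmath\log(p'/p))_+$. As $\delta\to0$, Fatou's lemma gives
\[
\F_L^V(\mu_T^L)-\F_L^V(\mu_0^L)\le\int_0^T\sum\jmath\log(p'/p)\,dt,
\]
and \eqref{eq:split} follows.

Under the additional hypotheses, \eqref{eq:split} and \eqref{eq:Amac} show that
\[
\limsup_LL^{-d}\Bigl(\F_L^V(\mu_T^L)+\int_0^T\Psi_L+\int_0^T\Psi^\star_L\Bigr)\le\F^V(\rho_T)+\cE(\rho)+\cE_V^\star(\rho).
\]
Together with the lower bounds, this forces each term to converge.

It remains to treat the free energy at a time $t<T$. Split the integral in \eqref{eq:gir} at $t$. By \eqref{eq:fen} and \eqref{eq:conv}, applied on $[t,T]$, the rescaled part over $[t,T]$ has lower limit at least $\I^E_{[t,T]}(\rho)$. By definition $\I^E\le\I^E_{[0,t]}+\I^E_{[t,T]}$. So the rescaled action on $[0,t]$ has upper limit at most $\I^E_{[0,t]}(\rho)=\A^V_{[0,t]}(\rho)$. The previous argument then applies on $[0,t]$. \qed

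\subsection{Proof of Corollary~\ref{cor}}

The reference process has zero action. By Theorem~\ref{thm:main}(a), its limit points exist and are concentrated on paths with $\I^E=0$. Theorem~\ref{thm:uniq} then gives (i).

We prove (iii) by the standard argument \cite{Mar}. The proof of (ii) is the same, with the initial law kept fixed. Let $R_L=P^E_{L,\nu^V}$ and $I(\pi)=\F^V(\pi_0)+\I^E(\pi)$. For any observed process,
\[
\cH(P_L|R_L)=\F_L^V(\mu_0^L)+\A_L^E(P_L).
\]

Let $\mathcal C$ be closed. By \eqref{eq:A}, the probability that the mass exceeds $C_{\rm tot}$ decays at an exponential rate which tends to infinity with $C_{\rm tot}$. We may therefore assume that the mass is bounded on $\mathcal C$. Suppose that $-L^{-d}\log R_L(\pi^L\in\mathcal C)\to c<\infty$ along a subsequence, and let $P_L$ be $R_L$ conditioned on this event. Then $L^{-d}\cH(P_L|R_L)\to c$, so Theorem~\ref{thm:main}(a) applies. A limit point $Q$ satisfies $Q(\mathcal C)=1$. Along the corresponding subsequence, \eqref{eq:ent} and \eqref{eq:F} give $\liminf L^{-d}\F_L^V(\mu_0^L)\ge\int\F^V(\pi_0)\,dQ$. Hence $c\ge\int I\,dQ\ge\inf_{\mathcal C}I$.

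Let $\mathcal O$ be open, and let $\rho\in\mathcal O$ with $I(\rho)<\infty$. Let $\mu_0^L$ be $\nu^V$ conditioned on $\Theta_L$ lying in a neighbourhood of $\rho_0$ that shrinks slowly with $L$. By the static large deviation principle, these laws are admissible and $\limsup L^{-d}\F_L^V(\mu_0^L)\le\F^V(\rho_0)$. Theorem~\ref{thm:main}(b) provides $P_L$ with $Q_L(\mathcal O)\to1$ and $\limsup L^{-d}\cH(P_L|R_L)\le I(\rho)$. The lower bound follows from
\[
\cH(P_L|R_L)\ge-Q_L(\mathcal O)\log R_L(\pi^L\in\mathcal O)-\log2 .
\]

Finally, suppose that $I(\rho^n)\le c$. The masses of the $\rho^n$ are then bounded. From the recovery sequence of $\rho^n$ choose a member $P_{L_n}$, with $L_n$ increasing, whose rescaled entropy is at most $c+1/n$ and for which $Q_{L_n}$ is within $1/n$ of $\delta_{\rho^n}$. By Theorem~\ref{thm:main}(a) and the bound on the initial free energy just used, $(\rho^n)$ has a limit point with $I\le c$. So the rate function is good. \qed

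\subsection{Proof of Theorem~\ref{thm:sharp}}

Since $Z\ge1$, and $Z=\infty$ beyond $z_c$, we have $f(a)\le a\log z_c+\log Z(1)$. This gives the bound on $\F^0$. For a path $\sigma$ that is constant in time, $\cE(\sigma)=0$, and an integration by parts gives
\begin{equation}\label{eq:static}
\A^0(\sigma)=\tfrac12\cE_0^\star(\sigma)\le T\int_\Lambda\bigl|\nabla\sqrt{\phi(\sigma)}\bigr|^2 .
\end{equation}
Equality holds if $\sigma$ is smooth with values in $(0,a_c)$, as the choice $G=-\log\phi(\sigma)$ shows.

Divide $\Lambda$ into $n^d$ equal cubes. Points have zero capacity when $d\ge2$. So in each cube there is a smooth, compactly supported function $0\le\psi\le1$ which equals $1$ on some ball and has $\int|\nabla\psi|^2\le n^{-d-1}$. Let $a(z)$ be the mean density at fugacity $z$. The mass of $a(z\psi^2)$ increases continuously from $0$ as $z$ runs through $[0,z_c)$.

If this mass attains the mass of $\rho$ in the cube, let $\rho^n=a(z\psi^2)$ there, with the corresponding $z$. If it does not, then $a_c<\infty$. In that case take $z=z_c$ and add the missing mass as a constant density on the ball. In both cases $\phi(\rho^n)=z\psi^2$ on the cube, with $z\le z_c$. Thus $\rho^n\to\rho$ weakly, and \eqref{eq:static} gives $\A^0(\rho^n)\le Tz_c/n$.

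It follows that the lower semicontinuous envelope of $\F^0(\pi_0)+\A^0(\pi)$ is bounded on constant paths of a given mass. On the other hand, by the equality case of \eqref{eq:static}, $\A^0$ is unbounded on rapidly oscillating smooth densities of a fixed mass in $(0,a_c)$. \qed

\end{document}
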